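# On caustics and geodesics of smooth algebraic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ellipsoid is a sheet of the caustic of an algebraic system of rays (Chasles), and its geodesic flow is integrable (Jacobi). We prove converses for smooth hypersurfaces of degree $d\ge3$ satisfying an explicit open condition at infinity. In any dimension, the geodesic flow of such a hypersurface has no invariant algebraic hypersurface and no nontrivial Killing tensor, even locally. In particular, such a surface of $\mathbb P^3$ is never a caustic. For all these surfaces, and for very general hypersurfaces in any dimension, we also prove that a nonconstant local first integral satisfies no algebraic differential equation beyond its defining one.

## Introduction

Let $\mathcal Z=V(F)$ be a hypersurface of degree $d$ of $\mathbb P^n=\mathbb P(\mathbf W)$, with $n\ge3$ and coordinates $[x_1:\dots:x_n:t]$. We endow the chart $t=1$ with the complex bilinear form $\langle x,x\rangle=\sum x_i^2$. We write $\mathcal H^\infty=V(t)$, $\mathcal Z_\infty=\mathcal Z\cap\mathcal H^\infty$ and $\mathcal C_\infty=V(t,\langle x,x\rangle)$.

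For $n=3$, a **normal congruence** is a two-parameter family of non-isotropic lines which are locally the normals of an analytic surface. Its envelope is its **caustic**. The rays issued from a point $S$ and reflected on an algebraic mirror $\mathcal Y$ form an algebraic normal congruence. Josse and Pène [JP] computed the degree of its caustic $\Sigma_S(\mathcal Y)$, following work on focal loci [CT].

We consider the inverse problem: which surfaces are caustics? The rays of a normal congruence envelop geodesics on the caustic, so this is a question about geodesic flows. For instance, the common tangents to two confocal quadrics form a normal congruence. This theorem of Chasles is the geometric form of Jacobi's integration of the geodesics of the ellipsoid.

The search for other integrable algebraic surfaces goes back to Riemann and Darboux. Kozlov found topological obstructions for noncompact surfaces, and asked whether the generic cubic surface is non-integrable ([Ko1, Ko2], see also [RS]). Waters [Wa] proved the non-integrability of $xyz=1$ by applying Morales–Ramis theory along an explicit geodesic. Jaoui [Ja] obtained strong transcendence results in negative curvature. The analogous problem for planar billiards was solved by Bolotin [Bo] for nonsingular curves, and in general by Bialy and Mironov [BM] and Glutsyuk [Gl].

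Let $h$ be the Hessian bilinear form of $F$, let $h(v)=h(v,v)$, and set
$$N=(F_{x_1},\dots,F_{x_n},0),\qquad q=\sum F_{x_i}^2,\qquad r=h(N,N).$$
We call $\mathcal Z$ **admissible** if it is smooth, if $d\ge3$, and if $V(F,q,r,t)$ has codimension $4$ in $\mathbb P^n$ (is empty if $n=3$). The last condition involves only $\mathcal Z_\infty$. Every smooth hypersurface of degree $d\geq3$ becomes admissible after a general projective transformation.

**Theorem 1.** *An admissible surface of $\mathbb P^3$ is not a component of the caustic of any algebraic normal congruence. In particular, it is not a component of $\Sigma_S(\mathcal Y)$, for any $S\notin\mathcal C_\infty$ and any irreducible algebraic mirror $\mathcal Y$ whose general tangent plane is not isotropic.*

Let $\Delta=V(F,q)$ be the locus where the tangent hyperplane is isotropic. Let $\overline M$ be the smooth variety of pairs $(x,v)$ with $x\in\mathcal Z\setminus\mathcal H^\infty$, $v\in T_x\mathcal Z$ and $\langle v,v\rangle=1$. On $M=\overline M\setminus\{q=0\}$, the geodesic flow is generated by
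$$\Xi=v\cdot\partial_x-\frac{h(v)}q\,N\cdot\partial_v .$$
A **Killing tensor** is a first integral on the tangent bundle which is a homogeneous polynomial in $v$.

**Theorem 2.** *Let $\mathcal Z\subset\mathbb P^n$ be admissible, with $n\ge3$.*

1. *No algebraic hypersurface of $M$ is invariant under $\Xi$. In particular, $\Xi$ has no nonconstant rational or algebraic first integral.*
2. *Every holomorphic Killing tensor on a connected open subset of $\mathcal Z\setminus(\Delta\cup\mathcal H^\infty)$ is a constant multiple of a power of the metric.*

Local first integrals on $M$ always exist. The next result says that all of them are as transcendental as possible. We call $\mathcal Z$ **very general** if the coefficients of $F$ are algebraically independent over $\mathbb Q$.

**Theorem 3.** *Let $\mathcal Z$ be an admissible surface of $\mathbb P^3$, or a very general hypersurface of degree $d\ge3$ of $\mathbb P^n$. Let $u_0,\dots,u_{2n-4}\in\mathbb C(M)$ be coordinates on a connected open subset of $M$, with $\Xi u_0\ne0$. Let $I$ be a nonconstant holomorphic function on this set with $\Xi I=0$. Then $I$ and all its partial derivatives with respect to $u_1,\dots,u_{2n-4}$ are algebraically independent over $\mathbb C(M)$.*

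Thus no nonconstant first integral can be built from algebraic functions, quadratures, exponentials, abelian functions and solutions of linear ordinary differential equations. In the language of Malgrange [Ma], the transverse Galois groupoid is the whole symplectic pseudogroup.

**Example 4.** The convex hypersurface $x_1^4+\dots+x_n^4=1$ is admissible for every $n\geq3$. Indeed, at infinity $F,q,r$ are proportional to $\sum x_i^4$, $\sum x_i^6$, $\sum x_i^8$. By Vandermonde's determinant, these have no common zero in the plane $x_4=\dots=x_n=0$. The same argument applies to $x_1^3+\dots+x_n^3=1$.

Smoothness cannot be omitted, as caustics and surfaces of revolution show. We do not know whether the condition at infinity can be omitted, nor whether Theorem 3 holds for every admissible hypersurface when $n\ge4$.

All the proofs rest on $\Delta$, whose analogue on the mirror governs the base points in [JP]. Sections 1 and 2 describe $\Delta$ and the projective form of $\Xi$. Section 3 studies the geodesics meeting $\Delta$. Killing tensors are treated in Section 4, and invariant hypersurfaces in Section 5. Sections 6 and 7 lead to Theorem 3. We use freely that $\mathcal Z$ is simply connected (Lefschetz).

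## 1. Isotropic tangent hyperplanes

We identify the tangent space at $m\in\mathcal Z$ with $\ker dF_m/\mathbb Cm$. By Euler's identity, $h$ is well defined on it. Along $\Delta$ the vector $N$ is tangent to $\mathcal Z$, and at finite points it spans the kernel of the metric. Moreover
$$dq(v)=2h(N,v),\qquad dq(N)=2r.\tag{1}$$
From now on $\mathcal Z$ is admissible, and the $\Delta_j$ are the irreducible components of $\Delta$.

**Lemma 5.**

1. *$\Delta$ is reduced. At a general point of $\Delta_j$ we have $tr\neq0$, and $h$ is nondegenerate on the tangent space of $\mathcal Z$.*
2. *The form $h$ vanishes on the whole tangent space at only finitely many points.*
3. *No component of $\Delta\cap\mathcal H^\infty$ lies in $\mathcal C_\infty$.*
4. *If $n=3$, the curve $\mathcal Z_\infty$ is smooth. It meets $\Delta$ transversally at $2d(d-1)$ points, where its tangent direction is $N$.*

*Proof.* If $t$ or $r$ vanished on $\Delta_j$, then $V(F,q,r,t)$ would have codimension at most $3$. So $\Delta$ is reduced, by (1).

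The Gauss map of $\mathcal Z$ is finite, and the kernel of its differential is $\ker h$. This gives the second assertion. By (1), $\ker h$ is tangent to $\Delta_j$, on which the Gauss map is generically an immersion. This completes the first.

Let $m=(x,0)$ be a general point of a component of $\Delta\cap\mathcal H^\infty$. Then $r(m)\ne0$. Since $h(m,m)=0$, we get $N\notin\mathbb Cm$. The forms $dF$ and $dt$ are therefore independent and vanish on $N$, whereas $dq(N)\neq0$. If the component lay in $\mathcal C_\infty$, then $\langle x,\cdot\rangle$ would be a combination of $dF,dt,dq$. As $\langle x,N\rangle=0$, the form $dq$ would not occur, which would give $N\in\mathbb Cm$.

The last assertion also follows, because a singular point of $\mathcal Z_\infty$ would satisfy $N=0$, hence $q=r=0$. ∎

**Remark 6.** Let $\mathcal Z$ be any smooth hypersurface of degree $d\ge3$. A general choice of $\mathcal H^\infty$ makes $\mathcal Z_\infty$ smooth. Now let the quadratic form on $(\mathbb C^n)^\vee$ defining $q$ vary. The pairs (point of $\mathcal Z_\infty$, form) with $q=0$ make up an irreducible variety. On it $r\not\equiv0$, since $N$ can be any tangent vector to $\mathcal Z_\infty$. So $\mathcal Z$ is admissible for a general form.

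## 2. The geodesic field and its invariants

Let $\pi:P=\mathbb P(T\mathcal Z)\to\mathcal Z$ be the variety of pointed tangent lines. Let $H$ be the hyperplane class and $\sigma$ the Plücker class, so that $\operatorname{Pic}P=\mathbb Z\sigma\oplus\operatorname{Pic}\mathcal Z$. The variety $P$ is a quotient of
$$\mathcal T=\{(m,v)\in\mathbf W^2: F(m)=dF_m(v)=0,\ m\wedge v\ne0\}.$$
A function on $\mathcal T$ has **bidegree** $(a,k)$ if $K(\lambda m,\mu v+\mu' m)=\lambda^a\mu^kK(m,v)$. Such functions are the sections of $k\sigma+(a-k)H$, and they are polynomials of degree $k$ on the tangent spaces. Those of bidegree $(-1,1)$ are the 1-forms on $\mathcal Z$. The form $h$ has bidegree $(d-2,2)$. The homogenized metric $g=\sum(tv_i-x_iv_t)^2$ has bidegree $(2,2)$.

The formula for $\Xi$, with $m$ in place of $x$, defines a rational vector field on $\mathcal T$ with $\Xi g=0$. The field $\delta=q\,\Xi$ is regular, and
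$$\delta q=q\,dq(v),\qquad\delta h=q\,d^3F(v,v,v)-h\,dq(v).\tag{2}$$
Over $\Delta$ we have $\delta=-h\,\partial_N$, where $\partial_N=N\cdot\partial_v$.

Euler's identity gives $[m\cdot\partial_v,\Xi]=m\cdot\partial_m-v\cdot\partial_v$. Hence $\Xi$ sends bidegree $(k,k)$ to bidegree $(k-1,k+1)$. Killing tensors of degree $k$ are thus the solutions of $\Xi K=0$ of bidegree $(k,k)$. This equation is regular on all of $\mathcal Z\setminus\Delta$, infinity included.

**Definition 7.** An **invariant** is a family $(s_i)$, indexed by a Zariski open cover $(U_i)$ of $\mathcal Z$, with the following properties.

- The $s_i$ are nonzero regular sections over $\pi^{-1}(U_i)$, either of $\mathcal O(k\sigma)$, or of $\Omega_P^1(k\sigma)$ with $s_i(\delta)=0$.
- We have $s_i=u_{ii'}s_{i'}$, where the $u_{ii'}$ are the transition functions of a line bundle $L$ on $\mathcal Z$.
- The Lie derivative on $\mathcal T$ satisfies $\delta s_i=\rho_is_i$, with $\rho_i$ regular.

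Invariant hypersurfaces of $P$ give invariants, known as relative Killing tensors [Kr]. So do invariant hyperplane fields containing $\delta$, when defined by forms without divisorial zeros.

By the commutation rule above, $\kappa_i=\rho_i/q$ is a rational 1-form on $U_i$, with poles only on $\Delta$. Moreover $\kappa_i-\kappa_{i'}=d\log u_{ii'}$. So the $\kappa_i$ define a meromorphic connection on $L$.

**Lemma 8.** *Assume that there are integers $b_j$ such that $\rho_i=-b_j\,dq$ over $\Delta_j$. Then, after multiplication by rational functions on $U_i$ which are units outside $\Delta$, the $s_i$ glue to a section $s$ with $\Xi s=0$. If all the $b_j$ vanish, $s$ is regular on $P$.*

*Proof.* Multiply the $s_i$ by local equations of $\sum b_j\Delta_j$. The $\kappa_i$ become regular, so the new bundle $L$ has a holomorphic connection. Its complex Chern class is therefore zero, and it is trivial because $\mathcal Z$ is simply connected. We may then take $u_{ii'}=1$. The $\kappa_i$ glue to a holomorphic 1-form on $\mathcal Z$, which is zero. ∎

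## 3. Geodesics through $\Delta$

Geodesics meet $\Delta$ either with a cusp, or smoothly in an asymptotic direction. For real surfaces whose metric changes signature, this picture is due to Remizov and his coauthors (see [PR]). We need a holomorphic version in any dimension.

### 3.1. Cusps

Let $x_0\in\Delta$ satisfy $tr\ne0$. Near $x_0$, the metric is nondegenerate on the level sets of $y=q$. Choose coordinates $z$ which are constant on their orthogonal trajectories. Since $\det g$ is a unit times $q$,
$$g=y\,u(y,z)\,dy^2+g'(y,z)(dz),$$
with $u$ a unit and $g'$ nondegenerate. Put $y=\xi^2$, $w=\xi\dot y$, $p=g'\dot z$, and
$$\hat M=\{(\xi,z,w,p):\ uw^2+g'^{-1}(p)=1\},\qquad\hat\Delta=\{\xi=0\}.$$
Then $\hat\Delta$ is a smooth connected hypersurface of the manifold $\hat M$. Its complement is a double cover of the part of $M$ lying over a neighbourhood of $x_0$.

**Lemma 9.** *At the points of $\hat\Delta$ where $w\neq0$, the geodesic foliation extends regularly and is transverse to $\hat\Delta$.*

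*Proof.* There $(\xi,z,p)$ are coordinates. Lagrange's equations express $\dot z$ and $\dot p$ as holomorphic functions on $\hat M$, while $\dot\xi=w/(2\xi^2)$. Multiply $\Xi$ by $2\xi^2/w$. ∎

### 3.2. Saddles

A point $o=(x_0,v_0)\in\overline M$ is a **saddle** if $q=h(v_0)=0$, $r\ne0$ and $dq(v_0)\ne0$. By Lemma 5, over a general point of $\Delta_j$, the general asymptotic direction contains a saddle. When $n=3$, both asymptotic directions do.

Let $\mathcal N=T\overline M/\mathbb C\delta$ be the normal bundle of the foliation, defined where $\delta\neq0$. The variational equation gives it a connection along each leaf. A **transvection** is a unipotent map $A$ with $A-1$ of rank one.

**Lemma 10.** *Put $\lambda=dq(v)$. Near a saddle there are coordinates $(y,\eta,z)$ with $\{y=0\}=\{q=0\}$ and*
$$\delta/\lambda=a\,y\partial_y-b\,\eta\partial_\eta+y\eta X,$$
*where $X$ is a combination of the $\partial_{z_i}$, and $a=b=1$ on $\{y=\eta=0\}$.*

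*Around the origin of each $y$-axis $\{\eta=0,\ z=\mathrm{const}\}$, the monodromy of $\mathcal N$ is a transvection. Its fixed hyperplane is tangent to $\mathcal S=\{\eta=0\}$. The same holds for the $\eta$-axes and $\{y=0\}$.*

*Proof.* The functions $q,h$ are part of a coordinate system. The field $\delta/\lambda$ vanishes on $\{q=h=0\}$, where by (2) its eigenvalues are $1,-1,0,\dots,0$.

By the Briot–Bouquet theorem, each point $o(z)$ of this set lies on a smooth invariant curve $\psi_+(y,z)$ tangent to the eigenvector for $1$, and this curve depends holomorphically on $z$. For the eigenvalue $-1$, the corresponding curves $\psi_-(\eta,z)$ are the lines $v_0+\mathbb CN$. Written in any local coordinates, the chart $\psi_+(y,z)+\psi_-(\eta,z)-o(z)$ gives the stated form.

Along a $y$-axis, the normal variations $(\eta',z')$ satisfy
$$y\frac{d\eta'}{dy}=-\frac ba\,\eta',\qquad\frac{dz'}{dy}=\frac{\eta'X}{a}.$$
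The solutions with $\eta'=0$ are constant. There is another solution with $\eta'=y^{-1}+\cdots$ single-valued and $z'-X(o)\log y$ holomorphic. The $\eta$-axis is symmetric. It remains to show that $X(o)\ne0$, that is, that a logarithm occurs along the $\eta$-axis.

On the line $v=v_0+\epsilon N$, we have $h=\epsilon(\lambda(o)+r\epsilon)$. The variation $x'$ of $x$ satisfies $dx'/d\epsilon=-dq(x')\,v/h$. By (1), there is a solution with $dq(x')=1/h$, and then $dx'/d\epsilon=-v/h^2$. The residue of $v/h^2$ at $\epsilon=0$ is
$$\lambda(o)^{-2}\big(N-2rv_0/\lambda(o)\big).$$
It is nonzero because $N$ and $v_0$ are independent. ∎

**Corollary 11.** *The connection of $\mathcal N$ along the leaves does not extend to a flat holomorphic connection on $M$.*

*Proof.* Take a small circle in a $y$-axis, traversed twice. The substitution $q=\xi^2$ lifts it to the boundary of a disc of $\hat M$ transverse to $\hat\Delta$. Since $\hat\Delta$ is connected, this loop is freely homotopic in $\hat M\setminus\hat\Delta$ to a small circle in a leaf given by Lemma 9. The first loop has nontrivial monodromy, and the second has trivial monodromy. ∎

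**Corollary 12.** *If $n\ge4$, every invariant satisfies the assumption of Lemma 8.*

*Proof.* At a saddle $o$, the lowest order Taylor term of $s_i$ is an eigenvector for the linear part of $\delta/\lambda$. Its eigenvalue $\rho_i(o)/\lambda(o)$ is therefore an integer. Over a general point of $\Delta_j$, the cone $h=0$ is irreducible and spans the tangent space. So this integer is a constant $-b_j$, and the linear form $\rho_i+b_j\,dq$ vanishes. ∎

## 4. Polar curves and Killing tensors

**Lemma 13.** *Near a general point of $\Delta_j$, let $K=q^\mu B$ be a Killing tensor, with $\mu\in\frac12\mathbb Z$ and $B$ holomorphic and not identically zero over $\Delta_j$. Then $\mu$ is a nonnegative integer. Over $\Delta_j$ we have $B=h^\mu A$, where $A$ is polynomial in $v$ and $\partial_NA=0$.*

*Proof.* By (1) and (2), $h\,\partial_NB=\mu(\partial_Nh)B$ over $\Delta_j$. So on a general line $v+\mathbb CN$, the polynomial $B$ is a nonzero constant times $h^\mu$. On this line $h$ has two simple roots. ∎

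The next statement is the one that separates quadrics from the other hypersurfaces.

**Proposition 14.** *Let $\mu\geq0$ be an integer, and let $B\ne0$ be regular over $\Delta_j$, of bidegree $(k-\mu(2d-2),k)$. Assume that $B=h^\mu A$ over a general point, with $A$ polynomial in $v$ and $\partial_NA=0$. Then $\mu=0$ and $B^2/g^k$ is constant.*

*Proof.* We work over the normalization of $\Delta_j$. The bidegree of $A$ is $(k'-e,k')$, where
$$k'=k-2\mu,\qquad e=3\mu(d-2).$$

**Case $n\ge4$.** The forms $h$ and $g$ are nonzero outside codimension two in $\Delta_j$. For $h$ this is Lemma 5(2). For $g$ it follows from Lemma 5(3), since at infinity $g=\langle x,x\rangle v_t^2$, and $v_t\not\equiv0$ outside the finite set $N=0$. By Gauss's lemma, $A$ is regular, and so is $A/g$ whenever $g$ divides $A$ over a general point.

If $k'=0$, then $A$ is a nonzero section of $\mathcal O(-e)$, so $e=0$ and $A$ is constant. By induction, it suffices to show that $g$ divides $A$ when $k'>0$.

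Let $x\in\Delta_j$ be general, and let $v\in T_x\mathcal Z\setminus\mathbb CN(x)$ be isotropic. The plane $\Pi\subset\mathbb C^n$ spanned by $N(x)$ and $v$ is totally isotropic. The polar locus $\{m\in\mathcal Z:N(m)\in\Pi\}$ is defined by $n-2$ equations and lies in $\Delta$. So it contains an irreducible curve $\Gamma\subset\Delta_j$ through $x$, which we normalize.

At every point of $\Gamma$, the vectors of $\Pi$ are tangent to $\mathcal Z$. Thus $A|_\Pi$ is a section of $\operatorname{Sym}^{k'}\Pi^\vee\otimes\mathcal O_\Gamma(k'-e)$. Since $\partial_NA=0$, it is a section of $\Lambda^{k'}(k'-e)$, where $\Lambda\subset\Pi^\vee\otimes\mathcal O_\Gamma$ is the line subbundle annihilating $N$.

At a zero of $N$ on $\Gamma$, we have $F_t\ne0$ and $t=0$. The relation $F_t\,dt=-\langle N,dx\rangle$ then gives $\operatorname{ord}N<\operatorname{ord}t$. So $N$ has fewer than $\deg\Gamma$ zeros, counted with multiplicity, and
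$$-\deg\Lambda>(d-1)\deg\Gamma-\deg\Gamma\ge\deg\Gamma .$$
Hence $\Lambda^{k'}(k'-e)$ has negative degree, and $A(x,v)=0$. As $g$ has rank $n-2\ge2$ on $T_x\mathcal Z$, it divides $A$.

**Case $n=3$.** On $\Delta$, the vectors $m$ and $N$ are everywhere independent. The identity
$$\det(m,N,v,\cdot)=\ell(v)\,dF_m$$
defines a nowhere vanishing linear form $\ell$ of bidegree $(1,1)$ with kernel $\mathbb CN$. The regular function $g/\ell^2$ is constant on the connected curve $\Delta$. We rescale $\ell$ so that
$$g=\ell^2\quad\text{over }\Delta.\tag{3}$$

Now $A=\varphi\ell^{k'}$, where $\varphi$ is a rational section of $\mathcal O(-e)$ and $\varphi h^\mu$ is regular. The discriminant of $h$ is a nonzero section of $\mathcal O(4d-8)$ on $\Delta_j$. So the form $h$ has at most $2(d-2)\deg\Delta_j$ zeros, counted with multiplicity. Computing the degree of $\varphi$, we get $-3\mu(d-2)\ge-2\mu(d-2)$. Thus $\mu=0$ and $\varphi$ is constant. ∎

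*Proof of Theorem 2(2).* On $\mathcal Z\setminus\Delta$, the equation $\Xi K=0$ is a holomorphic linear system with the symbol of Killing's equation. It is therefore of finite type: the derivatives of order $k+1$ of $K$ are linear functions of the lower ones (see e.g. [KM]). So its solutions extend along all paths, and form a local system on $\mathcal Z\setminus\Delta$.

Consider a determination of $K$ near a general point $x_0\in\Delta_j$. In a flow box given by Lemma 9, $K$ is constant on the punctured leaves, so it is single-valued and holomorphic. A homogeneous polynomial is determined by its values at finitely many points of any open piece of the unit quadric. Hence the coefficients of $K$ are holomorphic in $(\xi,z)$.

This means that $K=K_0+q^{1/2}K_1$, with $K_0,K_1$ holomorphic at $x_0$. Both terms are Killing tensors, so $K_1=0$ by Lemma 13. The meridians of $\Delta$ normally generate $\pi_1(\mathcal Z\setminus\Delta)$, and so $K$ is single-valued. By Hartogs' theorem it is a global section of $k\sigma$, hence algebraic.

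Assume $K\ne0$, and let $\mu$ be its least order along the $\Delta_j$. Lemma 13 and Proposition 14, applied to $K/q^\mu$, give $\mu=0$. Thus a global Killing tensor vanishing over $\Delta$ is zero. The same statements give $K^2=c_jg^k$ over each $\Delta_j$, with $c_j\in\mathbb C$. So the Killing tensor $\prod_j(K^2-c_jg^k)$ is zero, and $K^2=cg^k$ for some $c$. We conclude because $g$ is squarefree on a general tangent space. ∎

## 5. Proof of Theorems 1 and 2

For surfaces the asymptotic cone is reducible, and we need a substitute for Corollary 12.

**Lemma 15.** *Let $n=3$, and let $Y\subset P$ be an irreducible curve of asymptotic directions with $\pi(Y)=\Delta_j$. Then $\sigma\cdot Y>H\cdot Y$.*

*Proof.* On the normalization of $Y$, let $R\subset\mathbf W^\vee\otimes\mathcal O$ be the bundle of linear forms vanishing on the asymptotic line. It has rank two and degree $-\sigma\cdot Y$. It contains the line subbundle $R_1$ spanned by $dF$, of degree $-(d-1)H\cdot Y$. This subbundle is isotropic for the quadratic form $Q(a)=a_1^2+a_2^2+a_3^2$ on $\mathbf W^\vee$.

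The form $Q$ is nondegenerate on a general fibre of $R$. Otherwise $dF$ would be in its kernel, so $N$ would lie on the asymptotic line and $r$ would vanish. Let $R_2$ be the second isotropic line subbundle. Then $Q$ gives a nonzero map $(R/R_1)\otimes(R/R_2)\to\mathcal O$, whence
$$2\,\sigma\cdot Y\ge(d-1)H\cdot Y-\deg R_2.$$

We have $\deg R_2\le0$, with equality only if $R_2$ is constant. In that case a fixed plane contains $\Delta_j$ and the asymptotic lines, which are generically transverse to $\Delta_j$. This plane is then the tangent plane, contradicting $R_2\neq R_1$. So $\deg R_2<0$, and the lemma follows from $d\geq3$. ∎

*Proof of Theorem 2(1).* An irreducible invariant hypersurface of $M$ gives an invariant hypersurface $D\subset P$ not contained in $\{g=0\}$. It dominates $\mathcal Z$, because the preimage in $M$ of a divisor of $\mathcal Z$ is not invariant. Let $(s_i)$ be the corresponding invariant, so that $D$ has class $k\sigma+L$.

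If Lemma 8 applies, we get a nonzero Killing tensor vanishing on $D$, which contradicts Theorem 2(2). By Corollary 12, this settles the case $n\ge4$.

Let $n=3$ and $d_j=\deg\Delta_j$. Over a general point of $\Delta_j$ we have $-h\,\partial_Ns_i=\rho_is_i$. So each linear factor of $s_i$ is proportional to $\ell$ or divides $h$. Let $\ell_1,\dots,\ell_{b_j}$ be the factors of the second kind, repeated according to multiplicity. Then
$$\rho_i=-h\sum_a\frac{\ell_a(N)}{\ell_a},\qquad\text{so}\qquad\rho_i(N)=-b_jr=-\frac{b_j}2\,dq(N).$$
By continuity, the last identity holds on all of $\Delta_j\cap U_i$. By Lemma 5(4), the restriction of $\kappa_i$ to $\mathcal Z_\infty$ has residue $-b_j/2$ at each point of $\Delta_j\cap\mathcal Z_\infty$. The residue theorem gives
$$L\cdot H=-\tfrac12\sum b_jd_j,\qquad\text{hence}\qquad L\cdot\Delta=-(d-1)\sum b_jd_j.\tag{4}$$

Consider the ruled surface obtained by pulling $P$ back to the normalization of $\Delta_j$. The curve $\{\ell=0\}$ has class $\sigma$ and consists of the normal lines $m\wedge N$. So $\sigma^2=d\,d_j$ on this surface. The pull-back of $D$ is
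$$(k-b_j)\{\ell=0\}+E_j+\text{fibres},$$
where $E_j$ is an effective sum of curves as in Lemma 15, with $H\cdot E_j=b_jd_j$. Intersecting with $\sigma$, we obtain
$$\sigma\cdot E_j\le d\,b_jd_j+L\cdot\Delta_j.$$
Summing and using (4), we get $\sum\sigma\cdot E_j\le\sum H\cdot E_j$. By Lemma 15, all the $E_j$ are zero. Thus $\rho_i=0$ over $\Delta$, and Lemma 8 applies. ∎

*Proof of Theorem 1.* Suppose that $\mathcal Z$ is a component of the caustic of an algebraic normal congruence. The rays, marked with their points of contact, form an algebraic surface $D\subset P$ dominating $\mathcal Z$. Locally, $D$ is given by a unit tangent field $v$ on $\mathcal Z$.

Normality means that some surface $x-u(x)v(x)$ is orthogonal to $v$, that is, $\langle v,dx\rangle=du$. So $v$ is a gradient of norm one, and its integral curves are geodesics. Hence $D$ is invariant, contradicting Theorem 2(1).

For the last assertion, the assumptions on $S$ and $\mathcal Y$ ensure that the general reflected ray is defined and is not isotropic. Reflection preserves normality, by Malus' theorem. ∎

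## 6. Galois groups of the variational equations

We follow the scheme used for the Painlevé equations in [Ca, CL]. After first integrals, one excludes invariant affine structures and invariant distributions.

Put $\nu=n-2$ and $\alpha=\langle v,dx\rangle$. The form $\omega=d\alpha$ is symplectic on the local leaf spaces of $\Xi$, which have dimension $2\nu$. Let $\mathrm{Symp}_e$ be the group of $e$-jets of symplectomorphisms of $(\mathbb C^{2\nu},0)$, so that $\mathrm{Symp}_1=\mathrm{Sp}$ is the symplectic group. The $e$-jets of Darboux charts of the leaf spaces form an algebraic principal $\mathrm{Symp}_e$-bundle on $M$, to which $\Xi$ lifts.

By Theorem 2(1), the differential field $(\mathbb C(M),\Xi)$ has field of constants $\mathbb C$. So this bundle has a Picard–Vessiot group $G_e\subset\mathrm{Symp}_e$, and $G_{e+1}$ maps onto $G_e$. We use the standard dictionary [PS]: for a representation $V$ of $\mathrm{Symp}_e$, the rational invariant subbundles of the associated bundle correspond to the $G_e$-stable subspaces of $V$, compatibly with tensor operations and morphisms.

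Theorem 2(1) has two further consequences. Invariant rational sections of these bundles are regular on $M$, since their polar divisors are invariant. Also, the hypersurface germ $\mathcal S$ of Lemma 10 is Zariski dense, since its Zariski closure is invariant.

**Lemma 16.** *The group $G_1$ contains a transvection.*

*Proof.* By Chevalley's theorem, $G_1$ is the stabilizer of a line in some representation. On a dense Zariski open set, the corresponding invariant line bundle is defined and its fibres have stabilizers conjugate to $G_1$. Since $\mathcal S$ is Zariski dense, this open set contains a small circle of some $y$-axis. The monodromy along this circle preserves the line bundle, and Lemma 10 applies. ∎

**Proposition 17.** *If $G_1=\mathrm{Sp}$, then $G_e=\mathrm{Symp}_e$ for every $e$.*

*Proof.* The kernel of $\mathrm{Symp}_2\to\mathrm{Sp}$ is the irreducible representation $\operatorname{Sym}^3\mathbb C^{2\nu}$. So if $G_2\ne\mathrm{Symp}_2$, then $G_2\cong\mathrm{Sp}$ is reductive. The projection from 2-jets to 1-jets of first integrals, modulo constants, then has an invariant rational splitting, which is regular on $M$.

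Such a splitting is a torsion-free connection $\nabla$ on the local leaf spaces. The tensor $\nabla\omega$ is $\mathrm{Sp}$-invariant and has odd order, so it is zero. The curvature is then an invariant element of $\Lambda^2\otimes\operatorname{Sym}^2$, so it is zero too. This contradicts Corollary 11. Hence $G_2=\mathrm{Symp}_2$.

The unipotent radical $U$ of $\mathrm{Symp}_e$ has Lie algebra $\bigoplus_{j=3}^{e+1}\operatorname{Sym}^j$, which is generated by $\operatorname{Sym}^3$ under the Poisson bracket. So $G_e\cap U$ maps onto $U/[U,U]$, and therefore equals $U$. ∎

**Corollary 18.** *If $G_1=\mathrm{Sp}$, the conclusion of Theorem 3 holds.*

*Proof.* The derivatives of orders $1$ to $e$ in $u_1,\dots,u_{2\nu}$ are linear coordinates on the bundle of $e$-jets of first integrals modulo constants. The algebraic relations over $\mathbb C(M)$ between these derivatives of $I$ form a $\Xi$-stable ideal. It corresponds to a $\mathrm{Symp}_e$-stable ideal of polynomials on the space of $e$-jets of functions vanishing at $0\in\mathbb C^{2\nu}$.

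By Darboux's theorem, the jets with nonzero differential form a single orbit. So if the ideal is nonzero, it contains a power of each first derivative, and $I$ is constant. Thus the derivatives of positive order are algebraically independent.

Suppose finally that $I$ is algebraic over the field generated over $\mathbb C(M)$ by its derivatives of orders $1$ to $e$, with $e\ge0$ minimal. Differentiating in $u_1$ gives a nontrivial relation involving derivatives of order $e+1$, which is impossible. ∎

## 7. Proof of Theorem 3

It remains to show that $G_1=\mathrm{Sp}$ in the two cases of the theorem.

**Lemma 19.** *Let $\theta\ne0$ be a regular 1-form on $M$ with $\theta(\Xi)=0$ and $d\theta=c\,\omega$, where $c\in\mathbb C$. Then $c\ne0$, and $\theta=c\alpha+dT$ for a holomorphic function $T$ on $M$.*

*Proof.* The form $\theta-c\alpha$ is closed. For $n\ge4$, the fibres of $M$ over $\mathcal Z$ are simply connected affine quadrics. For $n=3$ they are copies of $\mathbb C^*$. The period on such a fibre is locally constant, and it changes sign around $\Delta$, where $w$ becomes $-w$. So it vanishes.

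Hence, over each small ball of $\mathcal Z\setminus(\Delta\cup\mathcal H^\infty)$, the form has a primitive $T$. It is polynomial of bounded degree on the fibres, and $\Xi T=-c$. Its even and odd parts in $v$ satisfy $\Xi T_{\rm even}=0$ and $\Xi T_{\rm odd}=-c$.

Homogenize with $g$ and apply Theorem 2(2). We find that $T_{\rm even}$ is constant, and that $T_{\rm odd}$ is the only odd polynomial solution of its equation. So the functions $T_{\rm odd}$ glue. If $c=0$ they vanish, and then $\theta=0$. ∎

### 7.1. Admissible surfaces

Suppose that $G_1\ne\mathrm{SL}_2$. Its identity component is then solvable and contains a transvection, so $G_1$ has exactly one invariant line. The corresponding line subbundle of $\mathcal N^\vee$ is preserved by $v\mapsto-v$, by uniqueness. So it descends to $P$, and gives an invariant $(s_i)$ made of 1-forms without divisorial zeros.

By Lemma 10, near a saddle this line bundle is conormal to both $\{\eta=0\}$ and $\{y=0\}$. Thus
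$$s_i=\eta A\,dy+yB\,d\eta+y\eta C\,dz,$$
with $A\not\equiv0$ on $\{y=0\}$ and $B\not\equiv0$ on $\{\eta=0\}$. In the equation $\delta s_i=\rho_is_i$, take the coefficient of $dy$ on $\{y=0\}$, and that of $d\eta$ on $\{\eta=0\}$. At a general saddle we obtain
$$-\operatorname{ord}_\eta(A|_{y=0})=\rho_i/\lambda=\operatorname{ord}_y(B|_{\eta=0}).$$
Both orders are nonnegative, so $\rho_i=0$ there. The linear form $\rho_i$ thus vanishes on both asymptotic directions, hence identically over $\Delta$.

Lemma 8 now gives an invariant regular form $\theta\neq0$ on $\overline M$, whose pull-back to $\{q=0\}$ is zero. We have $d\theta=c\,\omega$, where $c$ is a rational first integral, hence a constant. By Lemma 19, $c\ne0$ and $\theta=c\alpha+dT$. The function $T$ extends holomorphically to $\overline M$, since $dT$ does.

On $\{q=0,\ \ell(v)=1\}$, formula (3) gives $dT=-c\alpha=-c\,\ell(dx)$. So $-T/c$ descends to a holomorphic function $\tau$ on $\Delta\setminus\mathcal H^\infty$, with
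$$d\tau^2=\langle dx,dx\rangle.\tag{5}$$
By Lemma 5(4), $\tau$ has at most simple poles at infinity. Thus $t\tau$ is a section of $\mathcal O_\Delta(1)$. As $\Delta$ is a complete intersection, this section is the restriction of a linear form, and $\tau=\langle a,x\rangle+b$.

Comparing leading terms in (5), we find that the $2d(d-1)$ points of $\Delta\cap\mathcal H^\infty$ lie on the conic $\langle a,x\rangle^2=\langle x,x\rangle$. But this conic meets the irreducible curve $\mathcal Z_\infty$ in at most $2d$ points. Since $d\geq3$, this is a contradiction, and $G_1=\mathrm{SL}_2$.

### 7.2. Very general hypersurfaces

Now let $\nu\ge2$ and $f=F(x,1)$. As in the Morales–Ramis method (see [CW]), we use one explicit geodesic.

Choose $0<a_1<\dots<a_\nu<1/2$, with $1,a_1,\dots,a_\nu$ linearly independent over $\mathbb Q$. In coordinates $(x_1,x_2,w_1,\dots,w_\nu)$ on $\mathbb C^n$, put
$$2f_0=x_1^2+x_2^2-1+\sum a_j^2w_j^2+(x_1+ix_2)\Big(\sum w_j\Big)^2 .$$
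The circle $\gamma=\{w=0\}$ is a geodesic of $V(f_0)$. With $\zeta=x_1+ix_2$ and $\vartheta=\zeta\,d/d\zeta$, its normal variational equation is
$$(\vartheta^2-a_j^2)w_j=\zeta\varphi,\qquad\varphi=\sum w_j.\tag{6}$$
Its monodromy around $\zeta=0$ has eigenvalues $\exp(\pm2\pi ia_j)\ne1$. By the implicit function theorem, the flow of every $f$ near $f_0$ has a leaf containing a loop with $\oint\alpha\ne0$.

The equality $G_1=\mathrm{Sp}$ is preserved by automorphisms of $\mathbb C$. So we may assume that our very general $f$ is near $f_0$.

**Lemma 20.** *If $G_1$ stabilizes a line in an irreducible representation $V$ of $\mathrm{Sp}$, then $V\cong\operatorname{Sym}^j\mathbb C^{2\nu}$ for some $j$.*

*Proof.* We first show that (6) has Galois group $\mathrm{Sp}$ over $\mathbb C(\zeta)$. Let $p(X)=\prod(X-a_j^2)$. The map $w\mapsto\varphi$ sends the Frobenius solutions of (6) to independent solutions of the hypergeometric equation
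$$p(\vartheta^2)\varphi=\zeta\,p'\big((\vartheta+1)^2\big)\varphi.$$
So the two equations are equivalent. A hypergeometric equation is irreducible when no root of one of its two polynomials is congruent modulo $\mathbb Z$ to a root of the other [Ka, §3.2]. This holds here by Rolle's theorem.

The monodromy generates a dense subgroup of a maximal torus of $\mathrm{Sp}$. It also generates the group of components of the Galois group, since this finite group corresponds to an unramified cover of $\mathbb C^*$. So the Galois group is connected, irreducible and of maximal rank. Proper connected reductive subgroups of maximal rank of $\mathrm{Sp}$ act reducibly [BS]. Hence the group is $\mathrm{Sp}$.

The invariant line bundle for $f$ is defined over a finitely generated extension of the field of its coefficients. So it spreads out over a variety dominating the space of polynomials of degree at most $d$. Restrict this family to a smooth curve having $f_0$ as a limit point, and saturate the line bundle on the smooth total space of the varieties $M$.

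Near a general point of $\gamma$, the saturated bundle has a generator $s$ without divisorial zeros, and $\Xi s=\kappa s$ with $\kappa$ regular. The restriction of $s$ to the fibre over $f_0$ is nonzero. Its lowest order term along $\gamma$, of order $j$ say, spans an invariant line for (6) in $V\otimes\operatorname{Sym}^j(\mathbb C^{2\nu})^\vee$. Schur's lemma concludes the proof. ∎

Let $\Lambda_0^p$ denote the primitive part of $\Lambda^p\mathbb C^{2\nu}$. For $2\leq p\leq\nu$, it is irreducible and is not a symmetric power.

**The group $G_1$ is irreducible.** Otherwise, take a minimal invariant subspace. It is symplectic or isotropic. A symplectic one gives an invariant line in $\Lambda^2_0$, and an isotropic one of dimension $p$ gives an invariant line in $\Lambda^p_0$. By Lemma 20, the subspace is a line. It is the only invariant line, since an invariant plane would also give a line in $\Lambda_0^2$.

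As in Section 7.1, we obtain an invariant on $P$ made of 1-forms. Corollary 12 and Lemma 8 give a nonzero invariant form $\theta$ on $M$ with $\theta(\Xi)=0$. The component of $d\theta$ in $\Lambda^2_0$ vanishes by Lemma 20, so $d\theta=c\,\omega$ with $c$ constant. By Lemma 19, $\theta=c\alpha+dT$ with $c\ne0$. Hence $\oint\alpha=0$ on every loop contained in a leaf, contrary to our choice of $f$.

**The group $G_1$ equals $\mathrm{Sp}$.** Let $\mathfrak h$ be the Lie algebra generated by the logarithms of the transvections of $G_1$. It is nonzero by Lemma 16, and $G_1$ normalizes it. So $\mathbb C^{2\nu}$ is a direct sum of nontrivial simple $\mathfrak h$-modules $V_i$.

Each transvection moves only one $V_i$. Its direction lies in that $V_i$ and is orthogonal to the others, and these directions span each $V_i$. Hence the $V_i$ are symplectic, mutually orthogonal and pairwise non-isomorphic, and $G_1$ permutes them. Write $\omega=\sum\omega_i$ accordingly.

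Suppose that there are at least two summands. Then $G_1$ fixes $\sum\omega_i\otimes\omega_i\in\operatorname{Sym}^2(\Lambda^2)$, which $\mathrm{Sp}$ does not fix. The nontrivial constituents of $\operatorname{Sym}^2(\Lambda^2)$ have highest weights among $(2,2)$, $(1,1)$ and $(1,1,1,1)$. This contradicts Lemma 20.

So $\mathfrak h$ acts irreducibly. An irreducible subalgebra of $\mathfrak{sp}$ generated by logarithms of transvections equals $\mathfrak{sp}$ [De, §4.4]. Thus $G_1=\mathrm{Sp}$, and Corollary 18 completes the proof of Theorem 3. ∎
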